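\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Singular fibers which occur in no pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Mb}{\overline{M}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\be}{{\bf e}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\vol}{{\rm v}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cI}{{\cal I}}
\newcommand{\wY}{\widetilde{Y}}

\begin{document}
\maketitle

\begin{footnotesize}
\noindent{\bf Contents}

\noindent\S1 {\bf Introduction}

\noindent\S2 {\bf Invariants of degenerations}

\noindent\S3 {\bf Realization of singular fibers}

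\noindent\S4 {\bf Sections vanishing on the boundary of $\Mb_g$}

\noindent\S5 {\bf Sections vanishing on the equisymmetric strata}

\noindent\S6 {\bf Fibered surfaces with a general maximal fiber}
\end{footnotesize}

\section{Introduction}

Each singular fiber in Kodaira's list \cite{Ko} occurs in an elliptic surface over $\bP^1$. The same holds in genus two, where Namikawa and Ueno \cite{NU} give a polynomial equation for each type. We show that this remains true up to genus $15$, and that in large genus it is false for almost all singular fibers.

Locally there is no obstruction. By Matsumoto--Montesinos \cite{MM}, the topological types of degenerations correspond bijectively to the conjugacy classes of pseudo-periodic maps of negative twist. Winters \cite{Wi} realized every numerical type over some algebraic curve. Ashikaga--Matsumoto \cite{AM} extended Kodaira's construction of basic members to all genera: a fibered surface is recovered from its monodromy and its orbifold moduli map. This leaves the question of which base curves carry an orbifold moduli map with a given local monodromy, and that is the question studied here.

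The terminology is fixed in \S1.1, and the results are stated in \S1.2.

\subsection{The base genus of a singular fiber}

A {\it fibered surface} is a relatively minimal fibration $f:S\to B$ of a compact complex surface over a compact Riemann surface, with general fiber of genus $g\geq3$. It is a {\it pencil} if $B=\bP^1$. A singular fiber $F$ {\it occurs} in $f$ if some fiber germ of $f$ has the topological type of $F$. No condition is put on the other fibers. The {\it base genus} $b(F)$ is the least genus of a curve $B$ over which $F$ occurs.

The monodromy of $F$ has a system of cut curves, which correspond to the nodes $P$ of the stable reduction. Let $\ell_P$ be the absolute value of the screw number of the cut curve, divided by the period of this oriented curve. The {\it length} of $F$ is $\ell(F)=\sum_P\ell_P$. For a semistable fiber it is the number of nodes.

We call $F$ {\it maximal} if it has $3g-3$ cut curves. The dual graph $\Gamma$ of its stable reduction is then trivalent, and $(\ell_P)$ is a vector in ${\bf R}^{3g-3}$ indexed by the edges of $\Gamma$.

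\subsection{Statement of the results}

There are three parts.

\medskip
{\bf (A)} We begin with existence.

\medskip\noindent
{\bf Main Theorem I} (Th.\ref{exist}) {\it
{\rm (i)} For each $g\geq3$ there is a constant $C_g$ such that $b(F)\leq C_g(1+\ell(F))$ for all singular fibers $F$ of genus $g$.

{\rm (ii)} If $g\leq15$, any finitely many singular fibers occur together in a pencil.}

\medskip
{\bf (B)} The principal result says that in large genus the bound (i) gives the true order of $b(F)$.

\medskip\noindent
{\bf Main Theorem II} (Th.\ref{main}, Cor.\ref{count}) {\it
There is $g_0$ with the following property. Let $g\geq g_0$. For each trivalent graph $\Gamma$ of genus $g$ there is a finite union $H_\Gamma$ of rational hyperplanes in ${\bf R}^{3g-3}$ such that, if $F$ is maximal with graph $\Gamma$ and $(\ell_P)\notin H_\Gamma$, then
$$b(F)\geq1+\frac{\ell(F)}{g-1},$$
and every fibered surface in which $F$ occurs has positive signature. Among all topological types with $\ell(F)\leq R$, the proportion of those not covered by this statement is $O(1/R)$ as $R\to\infty$.}

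\medskip
Thus almost no singular fiber of large genus is a reduction type of a curve over $\bC(t)$, and no table with polynomial equations like that of \cite{NU} can exist. The obstruction is not topological. Every mapping class of a closed surface is a product of right-handed Dehn twists, so every $F$ can be completed by Lefschetz fibers to a smooth fibration over the sphere.

The closest earlier result is that $\Mb_g$ is of general type for large $g$ (Harris--Mumford \cite{HM}, Eisenbud--Harris \cite{EH}). For recent work on covering curves and uniruled subvarieties, see \cite{Cov}. Such results concern curves which move in $\Mb_g$. They do not prevent countably many pencils from realizing the countably many topological types.

\medskip
{\bf (C)} The tool is a Teichm\"uller modular form which vanishes to high order on every degeneration. Let $\kappa=12\lambda-\delta$ on the moduli stack. The {\it area} $a(F)$, defined in \S2.1, measures the part of the stable reduction moved by the monodromy.

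\medskip\noindent
{\bf Theorem} (Th.\ref{form}) {\it
Let $\tau$ be a positive integer. For all large $g$, some multiple $k\kappa$ $(k>0)$ has a nonzero section which vanishes to order at least $k\tau\max\{\ell(F),a(F)\}$ on every degeneration with central fiber $F$.}

\medskip
This contains the existence of effective divisors of arbitrarily small slope, a question discussed in \cite{CFM}. It also confines the rational curves of $\Mb_g$ to a proper subvariety. We prove it in full because we know no published reference, and we claim no priority for these two statements.

The idea of producing such a form by counting conditions is Tai's \cite{Tai}, who used it for Siegel modular forms. Here the boundary imposes far more conditions than there are sections. We get around this by a differential inequality between consecutive genera, suggested by the Poisson law of Mirzakhani--Petri \cite{MP} for short geodesics. The numerical input is the growth of Weil--Petersson volumes \cite{Mi2}, \cite{MZ}.

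\section{Invariants of degenerations}

In \S2.1 we recall the orbifold moduli map and define the area. In \S2.2 we bound the Euler number of a fiber by its length and area, and record the global inequalities which will be used. Throughout, $n=3g-3$ and $\be(\theta)=e^{2\pi i\theta}$.

\subsection{Orbifold moduli maps}

Consider a degeneration over the $t$-disk with central fiber $F$ and pseudo-period $N$. After the base change $t=u^N$ it has a stable model with central fiber $X$. The map $u\mapsto\be(1/N)u$ induces an automorphism $\sigma$ of $X$ of order $N$.

The Kuranishi space $U_X\subset\bC^n$ has coordinates in which $\sigma$ is linear, and which include a smoothing coordinate $z_P$ for each node $P$. The orbifold moduli map is an arc $z(u)$ in $U_X$ satisfying
\begin{equation}\label{arc}
z(0)=0,\qquad z(\be(1/N)u)=\sigma z(u),\qquad z_P(u)\not\equiv0\ \text{ for all }P .
\end{equation}
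We use the following facts (\cite{MM}; \cite[\S6, Th.7.3]{AM}).

\medskip\noindent
(T1) We have $\ell_P=\ord_u z_P/N$. The topological type of $F$ determines, and is determined by, the oriented topological type of $(X,\sigma)$ together with the numbers $\ell_P$. The pairs $(X,\sigma)$ have finitely many topological types.

\noindent
(T2) Every arc (\ref{arc}) is the orbifold moduli map of a degeneration. If one pair $(X,\sigma)$ is fixed in each topological type, every topological type of $F$ is obtained from an arc (\ref{arc}) for one of these pairs.

\medskip
For a section $s$ of $k\kappa$ we put $\ord_F(s)=\ord_u s(z(u))/N$. This depends on the analytic germ of the degeneration. The boundary $\delta$ is given in $U_X$ by $\prod z_P=0$. Hence
\begin{equation}\label{ordell}
\ord_F(s)\geq j\,\ell(F)\qquad\text{if } s\in H^0(k\kappa-j\delta).
\end{equation}

The {\it support} of $\sigma$ is the union of the components of $X$ on which $\sigma$ is not the identity. The other components are called {\it fixed}. The {\it area} $a=a(F)$ is the degree of $\omega_X$ on the support.

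The normalization of the support splits into $\sigma$-orbits of components $O_1,\dots,O_q$. Let $a_j$ be the degree of $\omega_X$ on $O_j$, and let $N_j\geq2$ be the order of $\sigma$ on $O_j$. Let $h_j$ be the genus of $O_j/\sigma$. On this quotient we mark the $r_j$ images of the points over nodes, called {\it ends}, and the $p_j$ other branch points, called {\it cone points}. If the latter have orders $\lambda_i$, then
\begin{equation}\label{RH}
a_j=N_j\Big(2h_j-2+r_j+\sum_i(1-1/\lambda_i)\Big).
\end{equation}
The bracket is positive, hence at least $1/42$. Therefore
\begin{equation}\label{small}
N_j\leq42a_j,\qquad N_j(2h_j+r_j+p_j)\leq170a_j .
\end{equation}
By stability, the support has at most $a$ components, and at most $3a$ points of its normalization lie over nodes. For a node $P$, we write $N_P,N'_P$ for the numbers $N_j$ belonging to its two branches, with the value $1$ on a fixed component.

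\subsection{Euler numbers}

Put $e(F)=\chi_{\rm top}(F)-(2-2g)$.

\begin{lemma}\label{euler}
There is an absolute constant $C_0$ such that $e(F)\leq C_0(\ell(F)+a(F))$.
\end{lemma}

\begin{proof}
If both branches of $P$ are fixed, then $z_P$ is $\sigma$-invariant and $\ell_P$ is a positive integer. Hence $X$ has $\nu\leq\ell+3a$ nodes, and $\chi_{\rm top}(X)=2-2g+\nu$. The support has Euler number at least $-a$, and its quotient has Euler number at most $2a$. So $\chi_{\rm top}(X/\sigma)\leq2-2g+\nu+3a$.

The normally minimal model is obtained from $X/\sigma$ by inserting trees of rational curves (\cite[Chap.3]{MM}, \cite[\S\S6.1, 6.2]{AM}). There is a chain at each cone point. At each orbit of nodes there is a chain, which carries two more curves in the amphidrome case.

The multiplicities along a chain form a convex sequence of positive integers. At a cone point they decrease strictly from $N_j$. At a node they start from $N_P$, and they either end at $N'_P$ or never increase. Each step at which they are constant contributes at least $1$ to the absolute value of the screw number ${\bf s}$. Thus the number of curves inserted is at most $N_j$ in the first case, and at most $N_P+N'_P+|{\bf s}|+2$ in the second.

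The sum of $|{\bf s}|$ over the orbits of nodes is at most $2\ell$. By (\ref{small}), the total number of inserted curves is $O(\ell+a)$. Each adds $1$ to the Euler number, and passing to the relatively minimal model does not increase it.
\end{proof}

Let $f:S\to B$ be a fibered surface with fibers $F_p$, and let $b$ be the genus of $B$. Put
$$K_f^2=K_S^2-8(g-1)(b-1),\qquad e_f=c_2(S)-4(g-1)(b-1)=\sum_pe(F_p)\geq0 .$$
The signature of $S$ is $(K_f^2-2e_f)/3$. If $S$ is birationally ruled, then $K_S^2\leq2c_2(S)$. Otherwise $K_S^2\leq3c_2(S)$ by the Miyaoka--Yau inequality \cite{Mj}. In both cases
\begin{equation}\label{MY}
K_f^2\leq3e_f+4(g-1)\max\{b-1,0\}.
\end{equation}
If $f'$ is a semistable reduction of $f$ by a base change of degree $d$, then $K_{f'}^2\leq dK_f^2$ (\cite{Tan}). Moreover $K_{f'}^2$ is the degree of $\kappa$ on the new base. Hence, if a section $s$ of $k\kappa$ does not vanish at the general fiber of $f$, then
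\begin{equation}\label{deg}
kK_f^2\geq\sum_{p\in B}\ord_{F_p}(s).
\end{equation}

\section{Realization of singular fibers}

In \S3.1 we show that each topological type is determined by a suitable jet whose order is linear in the length. In \S3.2 we interpolate this jet by an algebraic curve.

\subsection{Finite determinacy}

Let $M_g^0$ be the locus of smooth curves without automorphisms. It carries a universal curve. Fix a finite surjective map $\pi:\Mb_g\to\bP^n$ from the coarse space. Fix a hypersurface $D=\{\Phi=0\}$ such that, over $\bP^n\setminus D$, the map $\pi$ is \'etale and its fibers lie in $M_g^0$.

\begin{lemma}\label{jet}
There is $C=C(g)$ with the following property. For each $F$ there are an arc $\alpha(t)$ in $\Mb_g$, not contained in $\pi^{-1}(D)$, and an integer $K\leq C(1+\ell(F))$ such that the following holds. If $K'\geq K$ and $\gamma\equiv\pi\alpha \bmod t^{2K'}$ is an arc in $\bP^n$, then $\gamma\not\subset D$, and $\gamma$ has a lift $\alpha'\equiv\alpha \bmod t^{K'}$ along which the universal curve degenerates with the type of $F$.
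\end{lemma}

\begin{proof}
By (T2), the type of $F$ is given by an arc $z^0$ for one of finitely many pairs $(X,\sigma)$. Let $\Psi:U_X\to\bC^n$ be the $\sigma$-invariant map given by $\pi$ in an affine chart. Let $\mu$ be the multiplicity at $0$ of the nonzero function $J=(\Phi\circ\Psi)\det d\Psi$.

Choose an eigenbasis $\xi_i$ of $\sigma$, with eigenvalues $\be(n_i/N)$, $1\leq n_i\leq N$. Put $m=[\ell(F)]+1$ and
$$z(u)=z^0(u)+\sum_i c_iu^{Nm+n_i}\xi_i .$$
This arc satisfies (\ref{arc}) and has the same numbers $\ell_P$ as $z^0$.

In the coordinates dual to the $\xi_i$, some derivative $\partial^IJ(0)$ with $|I|=\mu$ is nonzero. By Taylor's formula at $z^0(u)$, the monomial $\prod(c_iu^{Nm+n_i})^{I_i}$ then occurs in $J(z(u))$. Hence for general $c$ we have $\ord_uJ(z(u))\leq\nu:=\mu N(m+1)$. Let $\alpha(u^N)$ be the image of $z(u)$ in $\Mb_g$, and put $K=(\mu+1)(m+1)$.

We have $\gamma(u^N)\equiv\Psi(z(u))\bmod u^{2NK'}$ and $NK'>\nu$. By Hensel's lemma for convergent power series, there is a unique arc $z'\equiv z\bmod u^{NK'}$ with $\Psi(z'(u))=\gamma(u^N)$. By uniqueness $z'$ is equivariant. The functions $J$ and $z_P$ have the same orders on $z'$ as on $z$. By (T1), the image $\alpha'$ of $z'$ is the required lift.
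\end{proof}

\subsection{Construction of fibered surfaces}

\begin{theorem}\label{exist}
{\rm (i)} We have $b(F)\leq C_g(1+\ell(F))$.

{\rm (ii)} If $3\leq g\leq15$, any finitely many singular fibers occur in one pencil.
\end{theorem}

\begin{proof}
(i) Let $\gamma:\bP^1\to\bP^n$ be the Taylor polynomial of $\pi\alpha$ of degree less than $2K$. Let $B$ be the normalization of the component of $\bP^1\times_{\bP^n}\Mb_g$ which contains the graph of $\alpha'$. The universal curve defines a fibered surface over $B$ in which $F$ occurs. The map $B\to\bP^1$ has degree at most $\deg\pi$, and it has at most $2K\deg D$ branch points. The Hurwitz formula gives (i).

(ii) A resolution of $\Mb_g$ is rationally connected for $g\leq15$ (\cite{Ve}, \cite{BV}). Hence it contains a rational curve with prescribed jets at finitely many points of $\bP^1$ (\cite{HT}). We obtain a map $\bP^1\to\Mb_g$ whose germ $\beta$ at each of these points agrees with the corresponding $\alpha$ modulo $t^{2K'}$, where $K'$ is as large as we please.

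Lemma \ref{jet} gives a lift $\alpha'$ of $\pi\beta$, and it suffices to show that $\alpha'=\beta$. Choose a function which is regular near $\pi^{-1}(\pi\alpha(0))$ and separates the lifts of $\pi\alpha$. Its discriminant with respect to $\pi$ has finite order on $\pi\alpha$, and for large $K'$ it has the same order on $\pi\beta$. So the order of contact of two distinct lifts of $\pi\beta$ is bounded independently of $K'$. Since $\alpha'\equiv\beta\bmod t^{K'}$, they coincide.
\end{proof}

\section{Sections vanishing on the boundary of $\Mb_g$}

In \S4.1 we compare the volumes of line bundles on a family of curves with those on its base. In \S4.2 we quote the estimates for Weil--Petersson volumes. In \S4.3 we show that a definite proportion of the sections of $k\kappa$ vanish to order $k\tau$ on $\delta$.

\subsection{Volumes and families of curves}

For a ${\bf Q}$-Cartier divisor $L$ on a projective variety of dimension $d$, put $\vol(L)=\lim h^0(kL)/k^d$, where $k$ is sufficiently divisible. Line bundles on moduli stacks are regarded as ${\bf Q}$-divisors on the coarse spaces.

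The following properties are standard (\cite[\S2.2, \S11.4]{La}). The function $\vol$ is continuous and homogeneous of degree $d$. It does not decrease when a pseudo-effective class is added. It equals $L^d/d!$ for nef $L$. Under a generically finite pull-back it is multiplied by the degree. The function $\vol^{1/d}$ is concave on the big cone. Finally, continuity gives, for fixed line bundles $L_i$,
\begin{equation}\label{unif}
h^0\Big(\sum m_iL_i\Big)\leq\vol\Big(\sum m_iL_i\Big)+o(|m|^d)\qquad(m_i\in\bZ).
\end{equation}

Let $p:T'\to T$ be a finite surjective map of projective varieties, with $T$ normal. We call $p_*L/\deg p$ the {\it mean} of a line bundle $L$ on $T'$.

\begin{lemma}\label{mean}
$\vol(L)\leq\deg p\cdot\vol(p_*L/\deg p)$.
\end{lemma}

\begin{proof}
We may assume that $L$ is big and, passing to the Galois closure, that $p$ is Galois. The conjugates of $L$ have the same volume, and their average is the pull-back of the mean. Now use concavity.
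\end{proof}

Let $\varpi:\cC\to T$ be a family of stable pointed curves with smooth general fiber, over a normal projective variety of positive dimension. Let $\omega$ be the relative dualizing sheaf twisted by the marked points. It is nef and relatively ample. Let $\chi$ be its degree on the fibers, and put $\kappa=\varpi_*(\omega^2)$.

Take $A$ ample on $T$ and a rational number $\epsilon>0$. Then $\omega+\epsilon\varpi^*A$ is ample. For large divisible $m$, a general member $H$ of $|m(\omega+\epsilon\varpi^*A)|$ is integral, and it is finite of degree $m\chi$ over $T$. By the projection formula,
\begin{equation}\label{multi}
\text{the mean of }\omega|_H\text{ is }\ \kappa/\chi+\epsilon A .
\end{equation}

\begin{lemma}\label{fib}
For $L$ on $T$ and $c>0$, we have $\vol(\varpi^*L+c\omega)\leq c\chi\cdot\vol(L+c\kappa/\chi)$.
\end{lemma}

\begin{proof}
Filter the sections of $k(\varpi^*L+c\omega)$ by their order of vanishing along $H$, which is at most $kc/m$. Since ${\cal O}_H(H)$ has a nonzero section, each graded piece has dimension at most $h^0(H,k(\varpi^*L+c\omega))$. By Lemma \ref{mean} and (\ref{multi}), the left side is at most $(c/m)\cdot m\chi\cdot\vol(L+c\kappa/\chi+c\epsilon A)$. Let $\epsilon\to0$.
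\end{proof}

After a finite covering of the base, the lemma applies to the forgetful map $\varpi:\Mb_{h,r+1}\to\Mb_{h,r}$ with $h\geq3$. For the forgetful maps in any genus, $\omega=\psi_{r+1}$, the class $\kappa$ is ample, and
\begin{equation}\label{forget}
\kappa=\varpi^*\kappa+\psi_{r+1},\qquad\psi_i=\varpi^*\psi_i+D_i,\qquad\delta=\varpi^*\delta+\sum_iD_i,
\end{equation}
where $D_1,\dots,D_r$ are the marked sections (see \cite{ACG}).

\subsection{Weil--Petersson volumes}

Let $v_{h,r}$ be the volume $\vol(\kappa)$ on $\Mb_{h,r}$, and write $v_g=v_{g,0}$. Put
$$\rho(\chi)=\beta^\chi\,\chi!\,(\chi+1)^{-3/2},\qquad\beta=4\pi^2(2\pi^2)^{-3/2}.$$
Mirzakhani \cite{Mi1} identified the Weil--Petersson volume $V_{h,r}(L_1,\dots,L_r)$ with $\int\exp(2\pi^2\kappa+\sum L_i^2\psi_i/2)$. She proved in \cite[\S3]{Mi2} that
$$V_{h,r}(L)\leq e^{\sum L_i/2}V_{h,r}(0),\qquad V_{h-1,r+4}(0)\leq V_{h,r+2}(0).$$
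For fixed $r$, Mirzakhani--Zograf \cite{MZ} proved that $V_{h,r}(0)$ is asymptotic to a positive constant times $(2h-3+r)!\,(4\pi^2)^{2h-3+r}/\sqrt h$.

The second inequality reduces upper bounds to the case $r\leq3$. So there is an absolute constant $C$ such that
\begin{gather}
v_{h,r}\leq C^{r+1}\rho(2h-2+r),\qquad v_{h,r}\geq C^{-1}\rho(2h-2+r)\ \ \text{for }r=0,2,\label{V1}\\
\vol\Big(\kappa+\sum x_i\psi_i\Big)\leq v_{h,r}\exp\Big(\pi\sum\sqrt{x_i}\Big)\qquad(x_i\geq0).\label{V2}
\end{gather}
We also need two elementary estimates, valid for $1\leq a\leq M$:
\begin{equation}\label{V3}
\sum_{0<i<M}\rho(i)\rho(M-i)\leq\frac CM\rho(M),\qquad\rho(M-a)\leq\Big(\frac CM\Big)^a\rho(M).
\end{equation}
They follow from $\rho(i)\rho(M-i)\leq\rho(M)/\binom Mi$ and $M!/(M-a)!\geq(M/e)^a$.

\subsection{A differential inequality}

From here to the end of \S5 we fix a positive integer $\tau$. The letters $C$ and $c$ denote positive constants which depend only on $\tau$ and may change from line to line. Put
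$$w_g(x)=\vol(\kappa-x\delta)/v_g\qquad(0\leq x\leq\tau).$$
This function is nonincreasing, and $w_g(0)=1$.

\begin{prop}\label{slope}
$\liminf_{g\to\infty}w_g(\tau)>0$.
\end{prop}

\begin{proof}
{\it Step 1}\quad We show that $w_g$ is Lipschitz and that, for $g\geq5$,
\begin{equation}\label{ode}
-w_g'(x)\leq C\big(w_{g-1}(x)+1/g\big)\qquad\text{almost everywhere}.
\end{equation}

The quotient $H^0(k\kappa-j\delta)/H^0(k\kappa-(j+1)\delta)$ injects into the sections of $k\kappa-j\delta$ on the disjoint union of $\Mb_{g-1,2}$ and the spaces $\Mb_{i,1}\times\Mb_{g-i,1}$. On each of these, $\kappa-x\delta$ restricts to
$$L_x=\kappa+x(\psi_1+\psi_2)-x\delta .$$
Sum over $j$ and use (\ref{unif}). We find that $v_g(w_g(x_1)-w_g(x_2))$ is at most the integral over $[x_1,x_2]$ of the sum of the volumes of $L_x$ on these spaces.

By (\ref{V1})--(\ref{V3}), the products contribute at most $C\sum_iv_{i,1}v_{g-i,1}\leq Cv_g/g$ to the integrand.

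On $\Mb_{g-1,2}$, (\ref{forget}) gives $L_x=\varpi^*(\kappa+x\psi_1-x\delta)+(1+x)\psi_2$. We apply Lemma \ref{fib} twice. For some $\eta,\eta'\in[0,C/g]$,
\begin{align*}
\vol(L_x)&\leq Cg\cdot\vol_{\Mb_{g-1,1}}\big((1+\eta)\kappa+x\psi_1-x\delta\big)\\
&\leq Cg^2\cdot\vol_{\Mb_{g-1}}\big((1+\eta')\kappa-x\delta\big)\\
&=Cg^2(1+\eta')^{3g-6}\,v_{g-1}\,w_{g-1}\big(x/(1+\eta')\big).
\end{align*}
By (\ref{V1}) this is at most $Cv_g\,w_{g-1}(x/(1+\eta'))$. Since $w_{g-1}\leq1$, all the $w_g$ with $g\geq4$ are $C$-Lipschitz. Hence $w_{g-1}(x/(1+\eta'))\leq w_{g-1}(x)+C/g$, and (\ref{ode}) follows.

\medskip
{\it Step 2}\quad Since $\kappa$ is ample, (\ref{V1}) gives
$$-w_g'(0)=\frac{\kappa^{n-1}\delta}{(n-1)!\,v_g}\geq\frac{v_{g-1,2}}{2v_g}\geq c.$$
The function $\log w_g$ is concave where it is finite. Hence $-w_g'\geq cw_g$ almost everywhere. By (\ref{ode}) and continuity,
\begin{equation}\label{down}
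w_{g-1}(\tau)\geq c\,w_g(\tau)-1/g .
\end{equation}

{\it Step 3}\quad For $g\geq M\geq5$, put $W=w_{g+1}+\dots+w_{g+M}$. By (\ref{ode}) we have $-W'\leq C(W+2)$, where $C$ does not depend on $M$. So $W(\tau)+2\geq(M+2)e^{-C\tau}$.

Fix $M$ so that the right side is at least $3$. Then $w_{g+j}(\tau)\geq1/M$ for some $1\leq j\leq M$. Applying (\ref{down}) $j$ times, with $c\leq1$, we get $w_g(\tau)\geq c^M/M-M/g$.
\end{proof}

\section{Sections vanishing on the equisymmetric strata}

Proposition \ref{slope} would suffice for semistable fibrations. To admit arbitrary fibers, we impose further conditions along the loci of curves with automorphisms. They are defined in \S5.1, counted for one stratum in \S5.2, and added up in \S5.3.

\subsection{Weighted vanishing conditions}

The pairs $(X,\sigma)$, where $X$ is stable of genus $g$ and $\sigma\neq{\rm id}$, form a smooth proper stack. We call its finitely many components $Y$ the {\it strata}. Locally $Y$ is the fixed subspace of $\sigma$ in $U_X$.

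A node between a fixed component and the support persists along $Y$, because $\sigma$ acts nontrivially on its smoothing coordinate. It follows that the area $a=a(Y)$ is constant on $Y$.

A function $\varphi$ on $U_X$ has {\it weight} $\theta\in(0,1)$ if $\varphi\circ\sigma=\be(\theta)\varphi$. The conormal bundle of $Y$ splits accordingly as $\bigoplus_\theta\cN_\theta$. Let $\cI_r$ be the ideal generated by the products of such functions whose weights add up to at least $r$. In linear eigencoordinates, it is generated by the monomials in the normal coordinates of total weight at least $r$.

On an arc (\ref{arc}), a function of weight $\theta$ has order at least $N\theta$ in $u$. So if a section $s$ of $k\kappa$ lies in $\cI_{k\tau a}$ at all points of $Y$, then
\begin{equation}\label{orda}
\ord_F(s)\geq k\tau\,a(F)
\end{equation}
for every degeneration whose pair $(X,\sigma)$ lies in $Y$.

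Filter ${\cal O}/\cI_{k\tau a}$ by the powers of the ideal of $Y$. We see that this requirement imposes at most
\begin{equation}\label{cond}
\sum_{\sum\theta m_\theta<k\tau a}h^0\Big(Y,\ {\cal O}(k\kappa)\otimes\bigotimes_\theta{\rm Sym}^{m_\theta}\cN_\theta\Big)
\end{equation}
linear conditions on $s$. Let $E(Y)$ be the upper limit of (\ref{cond}) divided by $k^n$, as $k\to\infty$.

\subsection{The conditions imposed by one stratum}

Let $(X,\sigma)$ be a general point of $Y$, and use the notation of \S2.1. No node has both branches fixed, since such a node could be smoothed within $Y$. So the fixed components are disjoint general pointed curves, say of types $(g_i,k_i)$ for $1\leq i\leq q'$. We have $q'\leq\sum k_i\leq3a$.

A {\it labelling} of $(X,\sigma)$ orders the fixed components, the orbits $O_j$, the marked points of each fixed component, and the ends and the cone points of each $O_j/\sigma$. Let $\wY$ be an irreducible component of the space of labelled general points of $Y$. It is generically finite over the coarse space of $Y$. By Riemann's existence theorem (cf. \cite[\S5.5]{AM}), it is also generically finite over
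$$Q=\prod_i\Mb_{g_i,k_i}\times\prod_j\Mb_{h_j,r_j+p_j}.$$
Put $v_Q=\prod v_{g_i,k_i}\prod v_{h_j,r_j+p_j}$.

\begin{prop}\label{one}
$\deg(\wY/Y)\cdot E(Y)\leq C^a\deg(\wY/Q)\cdot v_Q$.
\end{prop}

\begin{proof}
Let $d=\dim Y$. Choose a normal projective variety $T$, generically finite over $\wY$, with morphisms to the stack $Y$ and to $Q$. We may assume that the family over $T$ is glued from families of stable pointed curves $X_v$ with smooth general fibers. Let $\omega_v,\chi_v,\kappa_v$ be their invariants as in \S4.1.

The cotangent bundle of the moduli stack, pulled back to $T$, is a $\sigma$-equivariant extension of $\bigoplus_v\Omega_v$ by $\bigoplus_P{\cal O}(\psi_P+\psi'_P)$. Here $\Omega_v\subset\varpi_*\omega_v^2$ is the pull-back of the cotangent bundle of the moduli stack of $X_v$, and $\psi_P,\psi'_P$ are the cotangent lines of the branches of the node $P$.

\medskip
{\it Step 1}\quad We bound the total rank of the bundles in (\ref{cond}).

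An eigenvector in $\bigoplus_{v\in O_j}\Omega_v$ is a section of a bundle of degree at most $2a_j$ on $O_j$. Its zeros are $\sigma$-invariant, and a general orbit has $N_j$ points. So each eigenvalue, which is an $N_j$-th root of unity, has multiplicity at most $2a_j/N_j+1$. The product of the corresponding numbers $1/\theta$ is therefore at most
$$(N_j^{N_j}/N_j!)^{2a_j/N_j+1}\leq e^{2a_j+N_j}.$$

For an orbit of $m$ nodes, the weights are spaced by $1/m$, and each is at least $1/(N_PN'_P)$. So the product of the $1/\theta$ is at most $N_PN'_Pe^m$.

By (\ref{small}), the product of the $1/\theta$ over all $n-d$ normal coordinates is at most $C^a$. Hence the number of monomials of weight less than $k\tau a$ is asymptotic to
\begin{equation}\label{rank}
\frac{(k\tau a)^{n-d}}{(n-d)!\,\prod\theta}\leq C^ak^{n-d}.
\end{equation}
This proves the proposition if $d=0$. We now assume $d>0$.

\medskip
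{\it Step 2}\quad We replace the $\cN_\theta$ by line bundles.

An eigenvector is determined by its entries at one node, or one component, of each orbit. For one component $X_v$ of each $O_j$, choose a multisection $H$ as in (\ref{multi}), of degree greater than $2\chi_v$. Let $T'\to T$ be a finite normal covering on which all these $H$ split into sections.

Evaluation at these sections is injective on $\varpi_*\omega_v^2$. So on $T'$ each $\cN_\theta$ has a filtration whose quotients embed in direct sums of line bundles, with no increase of rank. Each of these line bundles is either some $\psi_P+\psi'_P$, or has mean $2\kappa_v/\chi_v+2\epsilon A$ over $T$.

Choose a basis of the function field of $T'$ over that of $Y$, with poles bounded by a divisor $G$. Multiplication by this basis shows that
$$\deg(T'/Y)\,h^0(Y,{\cal E})\leq h^0(T',{\cal E}(G))$$
for every vector bundle ${\cal E}$ on $Y$. We apply (\ref{unif}) and Lemma \ref{mean} to each monomial in the above line bundles, and then let $\epsilon\to0$. In view of (\ref{rank}), it remains to prove that
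\begin{equation}\label{goal}
\vol_T(L)\leq C^a\deg(T/Q)\,v_Q
\end{equation}
for each of the resulting classes
$$L=\kappa+\sum_j2x_j\frac{\kappa_{v}}{\chi_{v}}+\sum_Py_P(\psi_P+\psi'_P).$$
Here $v$ is the chosen component of $O_j$, and $P$ runs over the chosen nodes. The numbers $kx_j$ and $ky_P$ are the degrees of the monomial in the line bundles coming from $O_j$ and from $P$.

Let $k\alpha_j$ and $k\alpha_P$ be the corresponding parts of the weight of the monomial. Then
$$\sum\alpha_j+\sum\alpha_P\leq\tau a,\qquad x_j\leq N_j\alpha_j,\qquad y_P\leq N_PN'_P\alpha_P .$$

{\it Step 3}\quad We compare $L$ with a class on $Q$.

Mark also the points of $X_v\subset O_j$ which lie over the cone points. We may assume $T$ chosen so that the resulting stable family is an admissible covering of the family given by $T\to\Mb_{h_j,r_j+p_j}$. Its sheaf $\omega$ is then the pull-back of that of the quotient. By (\ref{forget}), adding marked points increases $\kappa$ and the $\psi$-classes by pseudo-effective classes.

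Write $\kappa_j$ and $\kappa_i$ for the classes $\kappa$ of the factors of $Q$. Modulo pseudo-effective classes we get
$$\sum_{v\in O_j}\kappa_v\leq N_j\kappa_j,\qquad\kappa_v/\chi_v\leq N_j\kappa_j/a_j,$$
and $\psi_P$ is at most the $\psi$-class $\bar\psi_P$ of the corresponding marked point on $Q$. Thus $L$ is at most the pull-back of
$$\sum_i\kappa_i+\sum_jN_j(1+2x_j/a_j)\kappa_j+\sum_Py_P(\bar\psi_P+\bar\psi'_P).$$
By (\ref{V2}) and homogeneity, the volume of this class is at most
$$v_Q\prod_j\big(N_j(1+2x_j/a_j)\big)^{d_j}\cdot\exp\Big(\pi\sum_P\big(\sqrt{y_P/N_P}+\sqrt{y_P/N'_P}\big)\Big),$$
where $d_j=\dim\Mb_{h_j,r_j+p_j}\leq255a_j/N_j$.

The $j$-th factor of the product is at most $\exp(255a_j+510\alpha_j)$. Also $\sqrt{y_P/N_P}\leq N'_P+\alpha_P$, and similarly for the other branch. By (\ref{small}) the sum over $P$ is at most $Ca$. This proves (\ref{goal}).
\end{proof}

\subsection{Summation over the strata}

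An end of $O_j/\sigma$ is {\it outer} if the nodes over it lie on fixed components, and {\it inner} otherwise. Let $r'_j$ be the number of inner ends.

\begin{lemma}\label{three}
$\varepsilon_j:=2h_j+r_j-r'_j/2-1\leq3a_j/4$.
\end{lemma}

\begin{proof}
By (\ref{RH}), $2h_j+r_j-1\leq[a_j/2]+1$. If $r'_j\geq1$, this gives $\varepsilon_j\leq[a_j/2]+1/2\leq3a_j/4$.

Suppose $r'_j=0$. Then all points of $O_j$ over nodes are fixed by $\sigma$. So $O_j$ is connected, of genus $g'$ say, and $a_j=2g'-2+r_j$. If $h_j=g'$, then either $g'=0$ and $r_j\leq2$, or $g'=1$ and $r_j=0$. Both contradict stability. Hence $h_j<g'$ and $\varepsilon_j\leq a_j-1$. Average this with $\varepsilon_j\leq a_j/2+1$.
\end{proof}

\begin{prop}\label{all}
$\sum_YE(Y)\leq Cg^{-1/4}v_g$ for large $g$.
\end{prop}

\begin{proof}
{\it Step 1}\quad We show that $|\Aut(X)|\leq C^a$ at a general point of $Y$.

The curve $X$ has at most $4a$ components. Order them so that each one after the first meets an earlier one. An automorphism which is the identity on the first $i$ components preserves the next. Hence $|\Aut(X)|\leq4a\prod_v|G_v|$, where $G_v$ is the group of automorphisms of $X_v$ preserving the set of marked points.

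On the support, $|G_v|\leq42\chi_v$ by Hurwitz's bound. A fixed component is a general pointed curve, so its $|G_v|$ is bounded by an absolute constant. This proves the claim.

Consequently the sum of $\deg(\wY/Y)$ over the components $\wY$ is at least $C^{-a}q!\prod r_j!\,p_j!$. By Proposition \ref{one},
\begin{equation}\label{EY}
E(Y)\leq\frac{C^a}{q!\prod r_j!\,p_j!}\sum_{\wY}\deg(\wY/Q)\,v_Q .
\end{equation}

{\it Step 2}\quad Fix $a$. The {\it type} of a labelled pair consists of the ordered lists $(a_j,N_j,h_j,r_j,p_j)$ and $(k_i)$, together with the set of inner ends. By (\ref{small}) there are at most $C^a$ types. Fix a type and the genera $g_i$.

We count the labelled pairs over a general point of $Q$. The $\bZ/N_j\bZ$-covering $O_j$ can be chosen in at most $N_j^{2h_j+r_j+p_j}$ ways. Put $r=\sum r_j$ and $r'=\sum r'_j$. The outer ends are matched with the marked points of the fixed components, in at most $(3a)^{r-r'}$ ways. The inner ends are matched by an involution, in at most $2^{r'}(3a)^{r'/2}$ ways. The equivariant gluings can then be chosen in at most $\prod N_j^{r_j}$ ways. By (\ref{small}), the sum of $\deg(\wY/Q)$ over all $Y$ and $\wY$ with these data is at most $C^aa^{r-r'/2}$.

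Next, (\ref{V1}) and (\ref{small}) give
$$\frac{v_{h_j,r_j+p_j}}{r_j!\,p_j!}\leq C^{a_j}(2h_j)!\leq C^{a_j}a^{2h_j},$$
and $1/q!\leq e^aa^{-q}$.

Finally, the positive integers $2g_i-2+k_i$ add up to $2g-2-a$. By (\ref{V1}) and (\ref{V3}), the sum of $\prod v_{g_i,k_i}$ over all choices of the $g_i$ is at most $C^a\rho(2g-2-a)\leq(C/g)^av_g$.

\medskip
{\it Step 3}\quad Substitute these estimates in (\ref{EY}). The total exponent of $a$ is $\sum\varepsilon_j$, which is at most $3a/4$ by Lemma \ref{three}. Since $a\leq2g$,
$$\sum_{a(Y)=a}E(Y)\leq(Ca^{3/4}/g)^a\,v_g\leq(Cg^{-1/4})^a\,v_g .$$
Now sum over $a\geq1$.
\end{proof}

\begin{theorem}\label{form}
For each $\tau$ and all sufficiently large $g$, there are $k>0$ and a nonzero section $s$ of $k\kappa$ such that
$$\ord_F(s)\geq k\tau\max\{\ell(F),a(F)\}$$
for every degeneration of genus $g$.
\end{theorem}

\begin{proof}
For divisible $k$, the space $H^0(k\kappa-k\tau\delta)$ has dimension $w_g(\tau)v_gk^n+o(k^n)$. By Propositions \ref{slope} and \ref{all}, we have $w_g(\tau)v_g>\sum_YE(Y)$ for large $g$. So for large divisible $k$, some nonzero $s$ in this space satisfies the conditions of \S5.1 on all strata. Now apply (\ref{ordell}) and (\ref{orda}).
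\end{proof}

\section{Fibered surfaces with a general maximal fiber}

In \S6.1 we show that a single maximal fiber with general lengths keeps a fibered surface out of the zero locus of $s$, and we draw the consequences. In \S6.2 we count the topological types.

\subsection{The lower bound for the base genus}

Fix an integer $\tau\geq6C_0+8$, with $C_0$ as in Lemma \ref{euler}. Let $g_0$ be such that Theorem \ref{form} holds for $g\geq g_0$, and let $s$ be the section which it provides.

A trivalent graph $\Gamma$ of genus $g$ is the dual graph of a unique stable curve $X$. The $z_P$ form a full coordinate system on $U_X$. Write $s=\sum_Ic_Iz^I$ there. By Dickson's lemma, the set of exponents $I$ with $c_I\neq0$ has finitely many minimal elements for the coordinatewise order. Let $H_\Gamma$ be the union of the hyperplanes $(I-I')\cdot x=0$, where $I\neq I'$ are minimal, and of their images under $\Aut(\Gamma)$.

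\begin{theorem}\label{main}
Let $g\geq g_0$, and let $F$ be maximal with graph $\Gamma$ and $(\ell_P)\notin H_\Gamma$. If $F$ occurs in a fibered surface $f:S\to B$, then $B$ has genus at least $1+\ell(F)/(g-1)$, and $S$ has positive signature.
\end{theorem}

\begin{proof}
We use the leading term argument familiar from tropical geometry. On the orbifold moduli map of $f$ at $F$, the monomial $z^I$ has order $N\sum I_P\ell_P$. All $\ell_P$ are positive and $(\ell_P)\notin H_\Gamma$. So exactly one term of $s$ has the least order. Hence $s$ does not vanish at the general fiber of $f$.

Put $\Lambda=\sum_p(\ell(F_p)+a(F_p))$, so that $\Lambda\geq\ell(F)>0$. By (\ref{deg}), Theorem \ref{form} and Lemma \ref{euler},
$$K_f^2\geq\frac\tau2\Lambda\geq3e_f+4\Lambda .$$
In particular $K_f^2>2e_f$, so the signature is positive. Comparing with (\ref{MY}), we get $(g-1)\max\{b-1,0\}\geq\Lambda\geq\ell(F)$.
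\end{proof}

\subsection{Counting topological types}

\begin{coro}\label{count}
Fix $g\geq g_0$. Among the topological types of singular fibers with $\ell(F)\leq R$, all but a proportion $O(1/R)$ satisfy
$$1+\frac{\ell(F)}{g-1}\leq b(F)\leq C_g(1+\ell(F)).$$
In particular, they occur neither over $\bP^1$ nor over an elliptic curve.
\end{coro}

\begin{proof}
By (T1), a type is given by one of finitely many pairs $(X,\sigma)$ and a vector $(\ell_P)$ with bounded denominators. The semistable maximal fibers alone give at least a positive constant times $R^{3g-3}$ types, for large $R$. The types which are not maximal, or whose vector lies in some $H_\Gamma$, number $O(R^{3g-4})$. Theorems \ref{main} and \ref{exist} apply to all the others.
\end{proof}

\begin{remark}
{\rm (i)} We have not computed $g_0$, and we do not know the first genus in which some singular fiber occurs in no pencil.

{\rm (ii)} The section $s$ comes from a dimension count. So the hyperplanes $H_\Gamma$ are not explicit, and the proof names no individual fiber. It also leaves open whether every trivalent graph occurs in a pencil for some choice of lengths.
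\end{remark}

\end{document}
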